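\documentclass{article}
\usepackage[hmargin=3.7cm,vmargin=3.7cm]{geometry}
\usepackage{amsmath,amssymb}
\newcommand{\bC}{{\bf C}}
\newcommand{\db}{\overline{\partial}}
\newcommand{\cA}{{\cal A}}
\newcommand{\cR}{{\cal R}}
\newcommand{\cZ}{{\cal Z}}
\newcommand{\fa}{\mathfrak{a}}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{thm}{Theorem}
\begin{document}

\title{Fefferman's measure, Sasaki-Einstein hypersurfaces and the volume of a singularity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

A strongly pseudoconvex hypersurface $M$ in a complex $n$-manifold with a holomorphic volume form $\Psi$ carries a natural measure, introduced by Fefferman \cite{kn:Fe}. When $M$ bounds a domain $\Omega$, one compares its total mass $A$ with the volume $V$ of $\Omega$ through the ratio $R=A/V^{n/(n+1)}$. Donaldson and Lehmann \cite{kn:DL} computed the second variation of $R$ at the sphere in $\bC^n$. They found that the sphere is locally a minimax: a minimum among its biholomorphic images and a maximum in the transverse directions. They conjectured that this holds globally. In this paper we prove a global minimax theorem in which the sphere is replaced by an arbitrary Sasaki-Einstein manifold. We also find the best constant in the underlying isoperimetric inequality at every isolated Calabi-Yau singularity.

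Write $\cR=(R/R(S^{2n-1}))^{n+1}$ and let $\cR_*(\Omega)$ be the infimum of $\cR$ over the holomorphic $n$-forms on $\Omega$. We allow $\Omega$ to have isolated singularities, and we prove
$$ \left(\frac{\max(Y(M),0)}{Y(S^{2n-1})}\right)^{n}\ \leq\ \cR_*(\Omega)\ \leq\ \frac{\widehat{\rm vol}(x)}{n^n}. $$
Here $Y$ is the CR Yamabe constant and $\widehat{\rm vol}(x)$ is the normalised volume of any smooth or canonical Gorenstein point $x\in\Omega$. Both inequalities come from one integral formula, set up in the second section. In the third section we obtain the upper bound from an isoperimetric inequality for the Bergman kernel at $x$ (Theorem 1). The lower bound is proved in the fourth (Theorem 2). In the fifth we deduce that the solutions of the minimax problem on a Calabi-Yau cone are exactly the Sasaki-Einstein hypersurfaces, and that every critical point of $R$, in any Calabi-Yau manifold, is such a global solution (Theorem 3). In the last section we show that the constant in Theorem 1 is optimal for every singularity, conical or not (Theorem 4).

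Our inner infimum runs over all holomorphic $n$-forms, whereas in \cite{kn:DL} it runs over those induced by embeddings in $\bC^n$. The minimising property that we prove therefore contains the one proposed there, while the maximising property refers to the enlarged class of forms.

For $n=2$ the second variation at the sphere had been computed by Barrett and Hammond \cite{kn:BH}. They also classified the critical points in $\bC^2$, using a theorem of S.-Y. Li, and introduced a biholomorphically invariant version of the ratio. On the ball, Theorem 2 is a contractive inclusion of a Hardy space in a Bergman space, of the kind proved by Kulikov \cite{kn:Ku} on the disc; see \cite{kn:Ka} for the approach to higher dimensions through complex hyperbolic isoperimetry. Our integral formula is a version with boundary of the calculation behind Berndtsson's positivity theorem \cite{kn:Be}, and our use of singular weights follows the idea of Berndtsson and Lempert \cite{kn:BL}. Section 4 is modelled on Ros's proof of the Heintze-Karcher inequality \cite{kn:Ros} and on Hijazi's conformal change of metric \cite{kn:Hi}. There are analogous inequalities for Poincar\'e-Einstein manifolds \cite{kn:CLW}.

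\section{The functionals}

Throughout, $n\geq 2$, $m=n-1$ and $\iota_k=i^{k^2}$. Let $Z$ be a normal Stein space of dimension $n$ with isolated singularities. By a {\it domain} we mean a connected open set $\Omega\Subset Z$ whose boundary $M$ is a smooth strongly pseudoconvex hypersurface in the regular part of $Z$. Then $M$ is connected and $\Omega$ has a strictly plurisubharmonic defining function. A strongly pseudoconvex domain in any complex manifold can be put in this form by contracting its compact subvarieties of positive dimension, and this does not alter $A$ or $V$.

Let $\cA$ be the space of square-integrable holomorphic $n$-forms on the regular part of $\Omega$ which are smooth up to $M$. Square-integrability is equivalent to extending holomorphically over a resolution of singularities.

Our contact forms are $\theta=-i\partial u\vert_M$, where $u$ is a defining function, negative in $\Omega$. We write $H=\ker\theta$, $v$ for the Reeb field and $d\sigma=\theta\wedge(d\theta)^m$. A section $\Phi$ of the canonical bundle $K$ along $M$ is determined by its restriction to $M$. This has the form $i\theta\wedge\chi$, where $\chi$ is of type $(m,0)$ on $H$ and is horizontal, meaning that $i_v\chi=0$. The section is CR when $d\Phi=0$ on $M$, that is, when $\theta\wedge d\chi=0$. Define $|\Phi|$ by
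$$ |\Phi|^2d\sigma=\iota_m\,\theta\wedge\chi\wedge\overline{\chi}, $$
and let $(\ ,\ )$ be the corresponding $L^2$ inner product on $M$. Replacing $\theta$ by $g\theta$ multiplies $d\sigma$ by $g^n$ and $|\Phi|^2d\sigma$ by $g^{-1}$. So for non-zero $\Psi\in\cA$ the quantities
$$ A=\int_M|\Psi|^{2n/(n+1)}d\sigma,\qquad V=\int_\Omega\iota_n\Psi\wedge\overline{\Psi},\qquad \cR(\Omega,\Psi)=\frac{A^{n+1}}{(2\pi nV)^n} $$
do not depend on $\theta$. Up to constant factors, $A$ and $V$ are the functionals of \cite{kn:DL}, and $\cR=1$ for the standard ball. We put $\cR_*(\Omega)=\inf_\Psi\cR(\Omega,\Psi)$.

If $\Psi$ has no zeros on $M$ there is a unique {\it normalised} contact form, for which $|\Psi|=1$. As in \cite{kn:DL}, we call $(\Omega,\Psi)$ {\it Sasaki-Einstein} if for this contact form $\Psi\vert_M=i\theta\wedge\chi$ with $L_v\chi=i\lambda\chi$, for a constant $\lambda>0$.

\medskip

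We shall compare $\cR$ with two invariants. For the first, let $S$ be the Webster scalar curvature of $\theta$, in the convention for which the unit sphere with $\theta=-i\partial|z|^2$ has $S=mn$. The conformal sub-Laplacian $P$ is defined so that $w^{2/m}\theta$ has scalar curvature $w^{-1-2/m}Pw$. Put
$$ Y(M)=\inf_w\frac{\int_M wPw\,d\sigma}{\Vert w\Vert^2_{L^{2n/m}}},\qquad y(M)=\frac{Y(M)}{2\pi mn}. $$
Jerison and Lee proved that $y=1$ for the sphere and that a smooth positive minimiser exists whenever $y<1$ \cite{kn:JL1}, \cite{kn:JL2}.

For the second, call $x\in Z$ a {\it Calabi-Yau point} if a punctured neighbourhood of $x$ carries a nowhere-vanishing, square-integrable holomorphic $n$-form $\Psi_0$. These are the smooth points and the canonical Gorenstein singularities. Let $\fa=(f_1,\dots,f_k)$ be an ideal whose zero set is $\{x\}$, with multiplicity $e(\fa)$. Its log canonical threshold $c(\fa)$ is the least $c$ for which $(\sum|f_j|^2)^{-c}\Psi_0\wedge\overline{\Psi}_0$ is not integrable near $x$. Set
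$$ \Theta(x)=n^{-n}\inf_{\fa}\ c(\fa)^n e(\fa). $$
By a theorem of Liu \cite{kn:Liu}, $n^n\Theta(x)$ is the normalised volume $\widehat{\rm vol}(x)$ of Li \cite{kn:Li1}. The number $\Theta(x)$ is positive, and equals $1$ at a smooth point.

Near $x$ any holomorphic $n$-form is $f\Psi_0$ with $f$ holomorphic. We say that a non-zero $\Psi\in\cA$ is {\it centred} at $x$ if it is $L^2$-orthogonal to all the square-integrable holomorphic forms on $\Omega$ with $f(x)=0$. In other words, it minimises $V$ for a given value of $f(x)$. Every domain containing $x$ has such a form, unique up to a factor, namely its Bergman kernel at $x$. (On a resolution this is the Bergman projection of a smooth compactly supported form, so it is smooth up to $M$ by Kohn's theorem \cite{kn:FK}.)

\begin{prop}
Suppose that $(\Omega,\Psi)$ is Sasaki-Einstein. Then $\Omega$ is biholomorphic to the set $\{r<1\}$ in a Ricci-flat K\"ahler cone. The vertex $o$ is a Calabi-Yau point and is the only point at which $\Psi$ is centred. Moreover $\cR(\Omega,\Psi)=\Theta(o)=y(M)^n$.
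\end{prop}

This assembles known results. Scale $\Psi$ so that $\lambda=n$. The flow of $v$ preserves the CR structure, so $M\times(0,\infty)$ is a K\"ahler cone. The form $r^n(r^{-1}dr+i\theta)\wedge\chi$ is holomorphic and has constant length, so the cone is Ricci-flat. Adding the vertex gives a normal affine variety \cite{kn:vC}. By the Hartogs extension theorem a normal Stein filling of $M$ is unique, so $\Omega=\{r<1\}$ and $\Psi$ is the form just written. Hence $V=A/n$ and
$$ \cR=\frac{A}{(2\pi)^n}=\frac{{\rm Vol}\,M}{{\rm Vol}\,S^{2n-1}}. $$
This volume ratio is $\Theta(o)$, by \cite{kn:LX}. The average of a holomorphic function $f$ over the torus generated by $v$ is the constant $f(o)$, so $\Psi$ is centred at $o$. It is centred nowhere else, since holomorphic functions separate points.

The Yamabe quotient of $\theta$ is $mnA^{1/n}$, so it remains to see that $\theta$ is a minimiser. We know this for the round sphere. In all other cases Bishop's inequality gives $A<(2\pi)^n$, so a minimiser exists. Wang \cite{kn:Wa} proved that on a closed Einstein pseudohermitian manifold other than the round sphere, the only contact forms of constant scalar curvature are the constant multiples of the given one. This completes the proof.

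\section{An integral formula}

In this section and the next two we work on a K\"ahler resolution of a neighbourhood of $\overline{\Omega}$, with K\"ahler form $\omega$, and we keep the name $\Omega$ for the resolved domain. Let $\varphi$ be a smooth real function on $\overline{\Omega}$ which vanishes on $M$. Define a function $g$ on $M$ by
\begin{equation} -i\partial\varphi\vert_M=g\,\theta. \label{eq:g}\end{equation}
We write $\partial_\varphi=\partial-\partial\varphi\wedge$, and $\langle\ ,\ \rangle_\varphi$ for the $L^2$ product on $\Omega$ with weight $e^{-\varphi}$. The subscript is omitted when $\varphi=0$, so $V=\Vert\Psi\Vert^2$.

The {\it boundary value} of a smooth $(m,0)$-form $\gamma$ on $\overline{\Omega}$ will mean $\Phi=i\theta\wedge\gamma\vert_M$. Since $(-1)^n\iota_n=-i\iota_m$, Stokes' theorem gives
\begin{equation} \langle\Psi,\partial_\varphi\gamma\rangle_\varphi=(\Psi,\Phi)\qquad\mbox{for all }\Psi\in\cA. \label{eq:stokes}\end{equation}

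\begin{lem}
Every smooth section $\Phi$ of $K\vert_M$ is the boundary value of a smooth $(m,0)$-form $\gamma$ with $\omega\wedge\db\gamma=0$ and $\partial_\varphi\gamma\in\cA$.
\end{lem}

The map $\gamma\mapsto\alpha=\omega\wedge\gamma$ is an isomorphism onto the $(n,1)$-forms. By the K\"ahler identities, $\partial_\varphi\gamma$ is a constant multiple of $\vartheta\alpha$, where $\vartheta$ is the weighted formal adjoint of $\db$. The form $\alpha$ lies in the domain of the Hilbert space adjoint $\db^*$ exactly when $\gamma$ has boundary value zero. Let $N$ be the weighted $\db$-Neumann operator, which preserves smoothness up to the boundary \cite{kn:FK}. Start from any $\alpha_0$ with the required boundary value and put
$$ \alpha_1=\alpha_0-\db^*N\db\alpha_0,\qquad \alpha=\alpha_1-N\db\vartheta\alpha_1. $$
Both corrections lie in the domain of $\db^*$. The first makes $\db\alpha_1=0$. The second is $\db$-closed and makes $\db\vartheta\alpha=0$. This proves the lemma.

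\begin{lem}
Let $\gamma$ have boundary value $\Phi$ and satisfy $\omega\wedge\db\gamma=0$. Put $B(\gamma)=-i\iota_m\int_Md\gamma\wedge\overline{\gamma}$. Then
\begin{equation}
\Vert\partial_\varphi\gamma\Vert^2_\varphi=\Vert\db\gamma\Vert^2_\varphi+B(\gamma)-\int_Mg|\Phi|^2d\sigma+\int_\Omega e^{-\varphi}\,i\partial\db\varphi\wedge\iota_m\gamma\wedge\overline{\gamma}. \label{eq:main}
\end{equation}
\end{lem}

Let $D=\partial_\varphi+\db$, so that $D^2\gamma=\partial\db\varphi\wedge\gamma$. Integrating $d(e^{-\varphi}D\gamma\wedge\overline{\gamma})$ gives
$$ \int_\Omega e^{-\varphi}\iota_nD\gamma\wedge\overline{D\gamma}=-i\iota_m\int_MD\gamma\wedge\overline{\gamma}+\int_\Omega e^{-\varphi}\,i\partial\db\varphi\wedge\iota_m\gamma\wedge\overline{\gamma}. $$
The form $\db\gamma$ is primitive of type $(n-1,1)$, so by the Hodge-Riemann relations the left hand side is $\Vert\partial_\varphi\gamma\Vert_\varphi^2-\Vert\db\gamma\Vert_\varphi^2$. On $M$ we have $D\gamma=d\gamma-ig\theta\wedge\gamma$, and (\ref{eq:main}) follows.

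\medskip

To understand $B$, write $\gamma\vert_M=a+i\theta\wedge\tau$, where $a$ and $\tau$ are horizontal of types $(m,0)$ and $(m-1,0)$. Thus $\Phi=i\theta\wedge a$. Let $\nabla_H$ be the horizontal part of the Tanaka-Webster connection.

\begin{lem}
If $\Phi$ is CR then
$$ B(\gamma)=\frac1m\int_M\left(S|\Phi|^2+|\nabla_H\Phi|^2\right)d\sigma+\int_M\iota_{m-1}\,\theta\wedge d\theta\wedge\tau\wedge\overline{\tau}. $$
The last term is positive unless $\tau=0$.
\end{lem}

Since $\theta\wedge da=0$, the cross terms between $a$ and $\tau$ vanish, by Stokes' theorem. The term quadratic in $\tau$ is the one displayed.

For the remaining term take a local coframe with $d\theta=i\sum\theta^j\wedge\overline{\theta^j}$, and write $a=f\,\theta^1\wedge\dots\wedge\theta^m$. Let $\varpi$ be the trace of the connection form. Then $d\varpi=\sum R_{j\overline{k}}\theta^j\wedge\overline{\theta^k}$ modulo $\theta$, and $S=\sum R_{j\overline{j}}$ (see \cite{kn:Lee}). The CR condition says that
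$$ \nabla f=df-f\varpi=f_0\theta+\sum f_j\theta^j. $$
The structure equations give $da\wedge\overline{a}=f_0\overline{f}\,\theta\wedge\theta^1\wedge\dots\wedge\overline{\theta^m}$. The $1$-form $\beta=\overline{f}\,\nabla f$ is globally defined, and modulo $\theta$
$$ d\beta=-\sum\left(f_j\overline{f_k}+|f|^2R_{j\overline{k}}\right)\theta^j\wedge\overline{\theta^k}. $$
So the identity $\int\beta\wedge(d\theta)^m=\int d\beta\wedge\theta\wedge(d\theta)^{m-1}$ reads
$$ -i\int_Mf_0\overline{f}\,d\sigma=\frac1m\int_M\left(\sum|f_j|^2+S|f|^2\right)d\sigma, $$
which proves the lemma.

If $|\Phi|$ is a non-zero constant then the $f_j$ vanish and $\beta=f_0\overline{f}\theta$. The same formula for $d\beta$ then gives, at each point,
\begin{equation} f_0=i(S/m)f. \label{eq:point}\end{equation}

\section{The upper bound}

\begin{thm}
If $\Psi$ is centred at a Calabi-Yau point $x\in\Omega$ then
$$ A^{n+1}\leq\Theta(x)\,(2\pi nV)^n. $$
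Equality holds if and only if $(\Omega,\Psi)$ is Sasaki-Einstein, and then $x$ is the vertex.
\end{thm}

On a circle-invariant domain about the origin in $\bC^n$ the standard form is centred at $0$, so this extends Proposition 3 of \cite{kn:DL}. For the proof we need weights which are singular at $x$ and whose Monge-Amp\`ere mass is nearly as small as possible. Let $\Sigma$ consist of $x$ and the singular points of $\Omega$.

\begin{lem}
For each $\epsilon>0$ there is a plurisubharmonic function $\varphi$ on $\Omega$ with the following properties. It is smooth on $\overline{\Omega}\setminus\Sigma$, vanishes on $M$ and tends to $-\infty$ at $\Sigma$. The form $e^{-\varphi}\Psi_0\wedge\overline{\Psi}_0$ is not integrable near $x$. The function $g$ of (\ref{eq:g}) is positive, and
$$ \int_Mg^nd\sigma\leq(2\pi n)^n\Theta(x)+\epsilon. $$
\end{lem}

Choose $\fa$ with $c^ne(\fa)$ close to $n^n\Theta(x)$, where $c=c(\fa)$. Take a resolution $\pi$, obtained by blowing up over $\Sigma$, on which $\fa$ becomes the ideal of a divisor $D$. There is an effective divisor $E$ with support $\pi^{-1}\Sigma$ such that $-E$ is relatively very ample. Let $f_j$ and $h_j$ be global generators of $\fa$ and $\pi_*{\cal O}(-E)$ near $\overline{\Omega}$. Let $\eta$ be a compactly supported cut-off function equal to $1$ near $\Sigma$, and let $u$ be a strictly plurisubharmonic defining function. For $\delta>0$ put
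$$ \psi=\eta\left(c\log\sum|f_j|^2+\delta\log\sum|h_j|^2\right)+bu. $$
When $b$ is large we have $i\partial\db\psi=\omega'+2\pi[D']$ on the resolution, where $D'=cD+\delta E$ and $\omega'$ is a K\"ahler form.

For $0<t<1$ the zero function is a subsolution of the Dirichlet problem
$$ (\omega'+i\partial\db w)^n=t\,(\omega')^n,\qquad w\vert_M=0. $$
The existence of a subsolution implies that there is a solution, smooth up to the boundary, with $\omega'+i\partial\db w>0$ \cite{kn:GL}. Take $\varphi=\psi+w$. Near $x$ we have $\varphi\leq c\log\sum|f_j|^2+O(1)$, which gives the non-integrability, and $g>0$ by the Hopf lemma. By Stokes' theorem
$$ \int_Mg^nd\sigma=t\int_\Omega(\omega')^n+(2\pi)^nD'\cdot(-D')^m. $$
As $\delta\to0$ the intersection number tends to $c^ne(\fa)$. The lemma follows on choosing first $\delta$ and then $t$ small.

\begin{prop}
Let $\Psi$ be centred at $x$ and let $\varphi$ be as in Lemma 4. Given a smooth $\Phi$, let $\gamma_0$ be a form supplied by Lemma 1 for the weight zero. Then
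\begin{equation} \frac{|(\Psi,\Phi)|^2}{V}+\int_\Omega(1-e^\varphi)|\db\gamma_0|^2\leq\int_Mg|\Phi|^2d\sigma. \label{eq:key}\end{equation}
\end{prop}

Suppose first that $\varphi$ is instead a smooth plurisubharmonic function vanishing on $M$, so $\varphi\leq0$. Let $\gamma$ be supplied by Lemma 1 for this weight, and put $F=\partial_\varphi\gamma$ and $G=\partial\gamma_0$. Apply (\ref{eq:main}) to the one form $\gamma$ with the two weights $\varphi$ and $0$, and subtract. The term $B(\gamma)$ cancels and the curvature term is non-negative, so
$$ \Vert\partial\gamma\Vert^2-\Vert F\Vert_\varphi^2+\int_\Omega(e^{-\varphi}-1)|\db\gamma|^2\leq\int_Mg|\Phi|^2d\sigma. $$
Now $\gamma-\gamma_0$ has boundary value zero. So $\partial(\gamma-\gamma_0)$ is orthogonal to $G$, by (\ref{eq:stokes}), and Lemmas 2 and 3 give
$$ \Vert\partial\gamma\Vert^2=\Vert G\Vert^2+\Vert\partial(\gamma-\gamma_0)\Vert^2\geq\Vert G\Vert^2+\Vert\db(\gamma-\gamma_0)\Vert^2. $$
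Again by (\ref{eq:stokes}), $\langle F,G\rangle=(F,\Phi)=\Vert F\Vert_\varphi^2$. Since $\Vert F\Vert\leq\Vert F\Vert_\varphi$ we get
$$ \Vert G-F\Vert^2\leq\Vert G\Vert^2-\Vert F\Vert^2_\varphi. $$
In particular $\Vert F\Vert_\varphi\leq\Vert G\Vert$. Combine these three inequalities with the elementary one $|p-q|^2+k|p|^2\geq\frac{k}{1+k}|q|^2$, for $k=e^{-\varphi}-1$. The result is
\begin{equation} \Vert G-F\Vert^2+\int_\Omega(1-e^\varphi)|\db\gamma_0|^2\leq\int_Mg|\Phi|^2d\sigma. \label{eq:smooth}\end{equation}

For the singular weight $\varphi$, apply this to regularised maxima $\varphi_k$ of $\varphi$ and $-k$. These are smooth and agree with $\varphi$ near $M$. The resulting forms satisfy $\Vert F_k\Vert_{\varphi_k}\leq\Vert G\Vert$, so a subsequence converges locally uniformly to a holomorphic form $F$. By Fatou's lemma $\Vert F\Vert_\varphi$ is finite and (\ref{eq:smooth}) still holds. Finiteness forces $F/\Psi_0$ to vanish at $x$, so $\langle\Psi,F\rangle=0$. Thus $(\Psi,\Phi)=\langle\Psi,G-F\rangle$, and (\ref{eq:key}) follows from the Cauchy-Schwarz inequality.

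\medskip

We can now prove Theorem 1. Taking $\Phi=g^{-1}\Psi$ in (\ref{eq:key}) gives
\begin{equation} \int_Mg^{-1}|\Psi|^2d\sigma\leq V. \label{eq:bl}\end{equation}
By H\"older's inequality
$$ A^{n+1}\leq\left(\int_Mg^{-1}|\Psi|^2d\sigma\right)^n\int_Mg^nd\sigma\leq V^n\left((2\pi n)^n\Theta(x)+\epsilon\right), $$
which proves the inequality. Proposition 1 gives equality in the Sasaki-Einstein case.

Conversely, suppose that equality holds. Scale $\Psi$ so that $A=V$; both are then equal to $(2\pi n)^n\Theta(x)$. Let $\varphi_j,g_j$ be given by Lemma 4 with $\epsilon=1/j$.

We claim that on each compact subset of $\Omega$ the $\varphi_j$ have a negative upper bound independent of $j$. If not, Hartogs' lemma and the maximum principle give a subsequence tending to $0$ in $L^1_{\rm loc}$ on the resolution. But $e^{-\varphi_j}$ fails to be locally integrable at some point of the compact fibre over $x$. By Skoda's theorem the Lelong number at that point is bounded below by a fixed positive constant. This contradicts the upper semicontinuity of Lelong numbers, and proves the claim. Comparison with a harmonic function on a collar of $M$ now gives $g_j\geq\delta$ for a fixed $\delta>0$.

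The functions
$$ \frac{n}{n+1}\,g_j^{-1}|\Psi|^2+\frac1{n+1}\,g_j^n-|\Psi|^{2n/(n+1)} $$
are non-negative, and by (\ref{eq:bl}) their integrals tend to zero. If $\Psi$ had a zero on $M$, they would have a uniform positive lower bound on a fixed neighbourhood of it. So $\Psi$ has no zeros on $M$, and we may take $\theta$ to be normalised. Put $\Phi=\Psi\vert_M=i\theta\wedge\chi$ in (\ref{eq:key}). The form $\gamma_0$ does not depend on $j$, and
$$ A+\int_\Omega(1-e^{\varphi_j})|\db\gamma_0|^2\leq\int_Mg_j\,d\sigma\leq(A+1/j)^{1/n}A^{m/n}. $$
The right hand side tends to $A$, so the claim above implies that $\db\gamma_0=0$.

Hence $d\gamma_0=G\in\cA$, and $G=f\Psi$ on $M$ for a CR function $f$. Write $\gamma_0\vert_M=\chi+i\theta\wedge\tau$. Both $\theta\wedge d\gamma_0$ and $\theta\wedge d\chi$ vanish, so $\theta\wedge d\theta\wedge\tau=0$ and $\tau=0$. Therefore $d\chi=if\theta\wedge\chi$, which gives $L_v\chi=if\chi$. The flow of $v$ preserves $\iota_m\theta\wedge\chi\wedge\overline{\chi}=d\sigma$, so $f$ is real, and a real CR function on $M$ is constant. Finally $fV=\langle\Psi,G\rangle=(\Psi,\Psi)=A$, so $f>0$. This completes the proof of Theorem 1.

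\section{The lower bound}

We begin with an inequality of Heintze-Karcher type, in which the contact form need not be related to $\Psi$.

\begin{prop}
If $\theta$ has $S>0$ then for every non-zero $\Psi\in\cA$
$$ V\leq m\int_M\frac{|\Psi|^2}{S}\,d\sigma. $$
If equality holds then $(\Omega,\Psi)$ is Sasaki-Einstein.
\end{prop}

Dolbeault cohomology in top degree vanishes on a connected non-compact manifold. So, after extending $\Psi$ smoothly past $M$, we can write $\Psi=\partial\gamma_1$ with $\gamma_1$ smooth on $\overline{\Omega}$. Let $\Phi$ be the orthogonal projection of the boundary value of $\gamma_1$ onto the CR sections. It is smooth, by the regularity of the Szeg\H{o} projection on a strongly pseudoconvex boundary \cite{kn:BS}, \cite{kn:Ko}. By (\ref{eq:stokes}) we have $(\Psi',\Phi)=\langle\Psi',\Psi\rangle$ for all $\Psi'\in\cA$. In particular $(\Psi,\Phi)=V$.

Let $\gamma$ be supplied by Lemma 1 for this $\Phi$ and the weight zero. Then $\partial\gamma-\Psi$ lies in $\cA$ and is orthogonal to $\cA$, so $\partial\gamma=\Psi$. Lemmas 2 and 3 give $V\geq m^{-1}\int S|\Phi|^2d\sigma$. Hence
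$$ 0\leq\int_M\frac Sm\left|\Phi-\frac mS\Psi\right|^2d\sigma\leq V-2V+m\int_M\frac{|\Psi|^2}{S}\,d\sigma, $$
which is the inequality.

If equality holds then $\Psi=(S/m)\Phi$ on $M$, and $\nabla_H\Phi$, $\tau$ and $\db\gamma$ all vanish. So $|\Phi|$ is a non-zero constant, and $S$ is a real CR function, hence constant. Thus $\theta$ is a constant multiple of the normalised contact form. Restricting $d\gamma=\Psi$ to $M$ gives $da=i(S/m)\theta\wedge a$, which is the Sasaki-Einstein condition.

\begin{thm}
If $Y(M)>0$ then $\cR(\Omega,\Psi)\geq y(M)^n$ for every non-zero $\Psi\in\cA$. Equality holds if and only if $(\Omega,\Psi)$ is Sasaki-Einstein.
\end{thm}

Since $Y>0$ the operator $P$ is invertible. By the strong maximum principle, $P^{-1}$ takes non-zero, non-negative smooth functions to positive ones. For a smooth $F>0$ put $w=P^{-1}F$. Proposition 3, applied to the contact form $w^{2/m}\theta$, gives
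\begin{equation} V\leq m\int_M|\Psi|^2\,\frac wF\,d\sigma. \label{eq:conf}\end{equation}
Take $F=(|\Psi|^2+\epsilon)^{1/2}$ and let $\epsilon\to0$. We obtain $V\leq mE$, where now
$$ w=P^{-1}|\Psi|,\qquad E=\int_M|\Psi|\,w\,d\sigma=\int_MwPw\,d\sigma. $$
The exponents $p=2n/(n+1)$ and $q=2n/m$ are conjugate, so
$$ E^2\leq\Vert\Psi\Vert_{L^p}^2\Vert w\Vert_{L^q}^2\leq A^{(n+1)/n}\,E/Y. $$
Therefore $YV\leq mA^{(n+1)/n}$, which is the stated inequality.

If equality holds then $|\Psi|^p$ is a constant multiple of $w^q$. The function $w$ has a positive lower bound, because $|\Psi|$ dominates some non-zero, non-negative smooth function. So $|\Psi|$ is positive and smooth, and (\ref{eq:conf}) is an equality for $F=|\Psi|$. By Proposition 3 the pair is Sasaki-Einstein. The converse is contained in Proposition 1.

\section{The minimax}

Theorems 1 and 2 give the bounds on $\cR_*(\Omega)$ displayed at the beginning of the paper. Their equality cases give the following.

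\begin{thm}
For a domain $\Omega$ and a non-zero $\Psi\in\cA$ the following are equivalent.
\begin{enumerate}
\item $\Psi$ has no zeros on $M$, and the first variation of $\cR$ under deformations of $M$ vanishes.
\item $(\Omega,\Psi)$ is Sasaki-Einstein.
\item $\cR(\Omega,\Psi)=\cR_*(\Omega)=\Theta(x)$ for some Calabi-Yau point $x\in\Omega$.
\end{enumerate}
If $Z$ is the cone over a Sasaki-Einstein manifold $M_0$, with a parallel holomorphic volume form and vertex $o$, then
$$ \max_{\Omega\ni o}\ \inf_{\Psi}\ \cR(\Omega,\Psi)=\frac{{\rm Vol}\,M_0}{{\rm Vol}\,S^{2n-1}}. $$
On every maximising domain the infimum is attained. The solutions of this problem are exactly the Sasaki-Einstein pairs $(\Omega,\Psi)$ with $o\in\Omega$.
\end{thm}

By Proposition 1 and Theorem 2, the second condition implies the third. Next suppose that $\cR_*(\Omega)=\Theta(x)$. Then the form centred at $x$ gives equality in Theorem 1, so it is Sasaki-Einstein and attains the infimum. By Proposition 1, $y(M)^n=\Theta(x)$. Any other minimising form gives equality in Theorem 2, and so is also Sasaki-Einstein. Thus the third condition implies the second.

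For the first condition, take $\theta$ normalised. By the first variation formula in Section 2 of \cite{kn:DL}, $M$ is critical exactly when the ``mean curvature'' ${\bf h}$ defined there equals a universal multiple of $A/V$. The function ${\bf h}$ is a universal multiple of the component of $L_v\chi$ along $i\chi$, which is $S/m$ by (\ref{eq:point}). The sphere is critical, with $S=mn$ and $A/V=n$, and this fixes the constant: the condition is $S=mA/V$. It holds for Sasaki-Einstein pairs, by the proof of Proposition 1. Conversely it gives equality in Proposition 3.

For the cone, Theorem 1 gives $\cR_*(\Omega)\leq\Theta(o)$, and equality holds for $\{r<1\}$. We have just seen that every solution is Sasaki-Einstein. If $(\Omega,\Psi)$ is Sasaki-Einstein and $o\in\Omega$, then either $o$ is singular and must be the vertex of $\Omega$, or $Z$ is smooth and $\Theta=1$ everywhere. In both cases $\cR(\Omega,\Psi)=\cR_*(\Omega)=\Theta(o)$. This completes the proof.

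\medskip

{\bf Remark}

For $Z=\bC^n$ the solutions are the domains biholomorphic to the ball, with constant multiples of the pulled-back standard form, by the equality case of Bishop's inequality. On any cone, with its parallel form, $\cR$ is invariant under dilations, so a boundary with constant ${\bf h}$ is critical and hence Sasaki-Einstein. For such hypersurfaces this removes from Proposition 2 of \cite{kn:DL} both the restriction $n=3$ and the hypothesis on the obstruction space.

\section{The best constant}

A Calabi-Yau point need not be the vertex of a Ricci-flat cone, and when it is not, the inequality in Theorem 1 is always strict. We now show that its constant still cannot be lowered.

We use the stable degeneration of the singularity. An isolated singularity is algebraic \cite{kn:Ar}, so we may take $Z$ to be affine, smooth away from $x$, with a nowhere-vanishing algebraic $n$-form $\Psi_1$. The facts we need are these.
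\begin{itemize}
\item There is an embedding $(Z,x)\subset(\bC^N,0)$, a positive real weight vector $\xi$ and an integral weight vector $\eta$ such that the iterated initial ideal ${\rm in}_\eta\,{\rm in}_\xi\,I_Z$ defines a K-polystable Fano cone $(C,\xi)$. In particular $C$ is a normal klt variety. The normalised volume of $\xi$ on $C$ is $n^n\Theta(x)$. This is due to Xu and Zhuang \cite{kn:XZ} and to Li, Wang and Xu \cite{kn:LWX}.
\item Let $T$ be the compact torus generated by $\xi$, and put $\Sigma={\rm Sing}\,C\cup\{0\}$. There is a $T$-invariant function $r$ on $C$, homogeneous of degree one for the weights $\xi$ and with $\log r$ locally bounded away from $0$. On $C\setminus\Sigma$ the function $r^2$ is smooth and is the potential of a Ricci-flat K\"ahler cone metric, whose volume form is the canonical measure of $C$ (\cite{kn:Li2}, Theorem 2.9; see also \cite{kn:Ng}). The volume of its link is $\Theta(x)\,{\rm Vol}\,S^{2n-1}$ \cite{kn:LX}.
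\end{itemize}

\begin{thm}
Every Calabi-Yau point $x$ lies in arbitrarily small domains whose centred forms have $\cR$ arbitrarily close to $\Theta(x)$. Thus
$$ \widehat{\rm vol}(x)=\sup\left\{\frac{A^{n+1}}{(2\pi V)^n}\ :\ x\in\Omega,\ \Psi\mbox{ centred at }x\right\}. $$
If $C$ is smooth away from its vertex then also $\sup_{\Omega\ni x}\cR_*(\Omega)=\Theta(x)$.
\end{thm}

The plan is to transplant the set $\{r<1\}$ from $C$ to $Z$. We must make sure that the singularities of $C$ neither carry volume in the limit nor spoil pseudoconvexity.

We first merge the two degenerations. Choose finitely many elements of $I_Z$ whose iterated initial forms generate $I_C$. Take a rational $\xi'$ close to $\xi$ in the Lie algebra of $T$, and then a small rational $\delta>0$. Let $a$ be a positive integral vector proportional to $\xi'+\delta\eta$. The $a$-initial forms of the chosen elements are their iterated initial forms. So the flat limit at $t=0$ of the varieties
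$$ Z_t=\{z:t^az\in Z\},\qquad t^az=(t^{a_1}z_1,\dots,t^{a_N}z_N), $$
is an $n$-dimensional subscheme of $C$, and hence is $C$.

The total space $\cZ$ of this family is normal, and $\cZ\setminus C\cong Z\times\bC^*$. The divisor of $dt\wedge\Psi_1$ is a multiple of $C=\{t=0\}$. Dividing by a power of $t$ gives a trivialisation $dt\wedge\Psi_t$ of $K_\cZ$. The limit $\Psi_0$ is a nowhere-vanishing algebraic form on $C\setminus\Sigma$. Such a form is unique up to a factor, so it is homogeneous and defines the canonical measure. Write $\mu_t=\iota_n\Psi_t\wedge\overline{\Psi}_t$.

\begin{lem}
Given a ball in $\bC^N$, there is a sequence of non-zero $t_j\to0$ such that $\mu_{t_j}\to\mu_0$ weakly on that ball.
\end{lem}

By inversion of adjunction (\cite{kn:KM}, Theorem 5.50) the pair $(\cZ,C)$ is plt. So on a log resolution the form $t^{-1}dt\wedge\Psi_t$ has a simple pole along the strict transform $\tilde{C}$ and no other poles. Let $\beta\geq0$ be a continuous compactly supported function on $\bC^N$, equal to $1$ on the ball. Consider the mean of $\int\beta\,\mu_t$ over $s<|t|<2s$, with respect to the measure $|dt/t|^2$. We compute it on the resolution with a partition of unity.

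Charts which avoid $\tilde{C}$ contribute nothing as $s\to0$. Near $\tilde{C}$ there are coordinates $(w_0,w')$ with $t=w_0h(w')$, and the integrand is $|w_0|^{-2}$ times a bounded continuous function. For fixed $w'$ with $h(w')\neq0$, the variable $w_0$ runs over an annulus of fixed modulus which shrinks to $0$. By dominated convergence the mean tends to $\int\beta\,\mu_0$. Hence $\limsup\int\beta\,\mu_{t_j}\leq\int\beta\,\mu_0$ along some sequence. The convergence is smooth over $C\setminus\Sigma$, so any weak limit of $\beta\mu_{t_j}$ is at least $\beta\mu_0$, and is therefore equal to it. This proves the lemma.

\medskip

Next we modify the potential. Choose $\kappa>0$ with $\kappa|z|^2<1/4$ on $\{r^2\leq2\}$. Let $h$ be a sum of squared moduli of $T$-homogeneous polynomials whose common zero set in $C$ is $\Sigma$. For small $\epsilon>0$ define
$$ \rho=\widetilde{\max}\left(r^2+\epsilon\log h,\ \kappa|z|^2\right). $$
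Here $\widetilde{\max}$ is a regularised maximum, equal to the maximum when its arguments differ by at least $1/4$. The function $\rho$ is $T$-invariant and strictly plurisubharmonic, and it equals $\kappa|z|^2$ near $\Sigma$. Extend it smoothly to $\bC^N$ so that $\rho\geq\kappa|z|^2$, with equality near $\Sigma$. For small $t$ it is then strictly plurisubharmonic on $Z_t\cap\{\rho\leq2\}$.

Take $t_j$ from Lemma 5 for the ball $\kappa|z|^2<2$. Choose $c\in(1-\epsilon,1)$ which is a regular value of $\rho$ on $C\setminus\Sigma$ and on every $Z_{t_j}\setminus\{0\}$. Let $\Omega_j$ be the component of $Z_{t_j}\cap\{\rho<c\}$ containing $0$. For large $j$ the map $z\mapsto t_j^az$ identifies it with a small domain about $x$ in $Z$.

Put $\Omega_0=C\cap\{\rho<c\}$ and $V_0=\mu_0(\Omega_0)$. Let $A_0$ be the Fefferman measure of $\partial\Omega_0\setminus\Sigma$ for the form $\Psi_0$. As $\epsilon\to0$, dominated convergence shows that $V_0$ tends to $\mu_0\{r<1\}$. The boundaries converge smoothly over compact subsets of $\{r=1\}\setminus\Sigma$. The calculation in Proposition 1 applies to the smooth part of the link, so
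\begin{equation} \liminf_{\epsilon\to0}\ \frac{A_0^{n+1}}{(2\pi nV_0)^n}\geq\Theta(x). \label{eq:model}\end{equation}

Now fix $\epsilon$. The function $s\mapsto\rho(e^{s\xi}z)$, for $z\in C$, is convex and bounded as $s\to-\infty$, so it is non-decreasing. Hence $\Omega_0$ is connected, and by normality so is $\Omega_0\setminus\Sigma$. Averaging over $T$ gives, for square-integrable holomorphic $f$,
\begin{equation} \int_{\Omega_0}f\,\mu_0=f(0)V_0. \label{eq:mean}\end{equation}
Let $f_j\Psi_{t_j}$ be the centred form on $\Omega_j$ with $f_j(0)=1$, and let $A_j,V_j$ be its functionals. By its minimising property and Lemma 5,
\begin{equation} \limsup V_j\leq\limsup\mu_{t_j}(\Omega_j)\leq V_0. \label{eq:vol}\end{equation}

We claim that a subsequence of the $f_j$ tends to $1$ locally uniformly over $\Omega_0\setminus\Sigma$, where the family is locally a product. Choose a holomorphic section $z(t)\in Z_t$ with $z(0)\in C\setminus\Sigma$ close to the origin. The discs
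$$ \zeta\mapsto\zeta^az(t_j\zeta),\qquad|\zeta|\leq1, $$
lie in $\Omega_j$ and have centre $0$. Their boundaries converge to the circle $\zeta^az(0)$ in $\Omega_0\setminus\Sigma$. In particular $\Omega_j$ is the component which approaches $\Omega_0\setminus\Sigma$. By (\ref{eq:vol}) a subsequence of the $f_j$ converges there to a holomorphic function $f$ with $\int|f|^2\mu_0\leq V_0$. By normality $f$ extends to $\Omega_0$, and the mean value property on the discs gives $f(0)=1$. Then (\ref{eq:mean}) gives
$$ \int_{\Omega_0}|f-1|^2\mu_0=\int_{\Omega_0}|f|^2\mu_0-V_0\leq0, $$
which proves the claim.

In a product chart about a point of $\partial\Omega_0\setminus\Sigma$, the hypersurfaces $\partial\Omega_j$ and the Fefferman measures of the $\Psi_{t_j}$ converge smoothly. The functions $f_j$, extended by zero, converge weakly in $L^2$ to the characteristic function of $\Omega_0$. Applying $\db$, we see that any weak $L^p$ limit of their boundary values is $1$, where $p=2n/(n+1)>1$. The $L^p$ norm is weakly lower semicontinuous, so $\liminf A_j\geq A_0$. Together with (\ref{eq:model}), (\ref{eq:vol}) and Theorem 1, this proves the first part of Theorem 4.

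If $\Sigma=\{0\}$ then, taking $\epsilon$ small and $j$ large, the boundary $\partial\Omega_j$ is $C^\infty$-close to the link $\{r=1\}$. The link has $y^n=\Theta(x)$, by Proposition 1. By Gray's theorem we may regard the contact distribution as fixed, and then the Levi metrics, volume forms and scalar curvatures converge uniformly. Since $Y>0$ for the link, its Yamabe energy controls $\int(|\nabla_Hw|^2+w^2)d\sigma$. So the ratios of the Yamabe quotients tend to $1$, uniformly in $w$, and $y(\partial\Omega_j)^n$ is close to $\Theta(x)$. Theorem 2 now gives the second part of Theorem 4.

\medskip

{\bf Remark}

When the link of $C$ is singular, Theorems 1 and 4 still give the exact constant for centred forms, and they show that $\cR_*(\Omega)<\Theta(x)$ for every $\Omega\ni x$. We expect that $\sup\cR_*=\Theta(x)$ in this case too, but we have not proved it. What is missing is a sharp estimate for forms which concentrate near the singular points of the link.

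\begin{thebibliography}{99}
\bibitem{kn:Ar} M. Artin, {\em Algebraic approximation of structures over complete local rings} Publ. Math. IHES 36 (1969)
\bibitem{kn:BH} D. Barrett and C. Hammond, {\em Remarks on variational problems for Fefferman's measure} arXiv:1109.5882
\bibitem{kn:Be} B. Berndtsson, {\em Curvature of vector bundles associated to holomorphic fibrations} Ann. of Math. 169 (2009)
\bibitem{kn:BL} B. Berndtsson and L. Lempert, {\em A proof of the Ohsawa-Takegoshi theorem with sharp estimates} J. Math. Soc. Japan 68 (2016)
\bibitem{kn:BS} L. Boutet de Monvel and J. Sj\"ostrand, {\em Sur la singularit\'e des noyaux de Bergman et de Szeg\H{o}} Ast\'erisque 34-35 (1976)
\bibitem{kn:CLW} X. Chen, M. Lai and F. Wang, {\em Escobar-Yamabe compactifications for Poincar\'e-Einstein manifolds and rigidity theorems} Adv. Math. 343 (2019)
\bibitem{kn:vC} C. van Coevering, {\em Examples of asymptotically conical Ricci-flat K\"ahler manifolds} Math. Z. 267 (2011)
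\bibitem{kn:DL} S. Donaldson and F. Lehmann, {\em Volume functionals on pseudoconvex hypersurfaces} arXiv preprint, May 2023
\bibitem{kn:Fe} C. Fefferman, {\em Parabolic invariant theory in complex analysis} Adv. Math. 31 (1979)
\bibitem{kn:FK} G. Folland and J. Kohn, {\em The Neumann problem for the Cauchy-Riemann complex} Princeton University Press 1972
\bibitem{kn:GL} B. Guan and Q. Li, {\em Complex Monge-Amp\`ere equations and totally real submanifolds} Adv. Math. 225 (2010)
\bibitem{kn:Hi} O. Hijazi, {\em A conformal lower bound for the smallest eigenvalue of the Dirac operator and Killing spinors} Comm. Math. Phys. 104 (1986)
\bibitem{kn:JL1} D. Jerison and J. Lee, {\em The Yamabe problem on CR manifolds} J. Differential Geom. 25 (1987)
\bibitem{kn:JL2} D. Jerison and J. Lee, {\em Extremals for the Sobolev inequality on the Heisenberg group and the CR Yamabe problem} J. Amer. Math. Soc. 1 (1988)
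\bibitem{kn:Ka} D. Kalaj, {\em The Gromov-Ros conjecture for rank-one symmetric spaces of noncompact type} arXiv:2607.20055
\bibitem{kn:Ko} J. Kohn, {\em The range of the tangential Cauchy-Riemann operator} Duke Math. J. 53 (1986)
\bibitem{kn:KM} J. Koll\'ar and S. Mori, {\em Birational geometry of algebraic varieties} Cambridge University Press 1998
\bibitem{kn:Ku} A. Kulikov, {\em Functionals with extrema at reproducing kernels} Geom. Funct. Anal. 32 (2022)
\bibitem{kn:Lee} J. Lee, {\em Pseudo-Einstein structures on CR manifolds} Amer. J. Math. 110 (1988)
\bibitem{kn:Li1} C. Li, {\em Minimizing normalized volumes of valuations} Math. Z. 289 (2018)
\bibitem{kn:Li2} C. Li, {\em Notes on weighted K\"ahler-Ricci solitons and application to Ricci-flat K\"ahler cone metrics} arXiv:2107.02088
\bibitem{kn:LWX} C. Li, X. Wang and C. Xu, {\em Algebraicity of the metric tangent cones and equivariant K-stability} J. Amer. Math. Soc. 34 (2021)
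\bibitem{kn:LX} C. Li and C. Xu, {\em Stability of valuations: higher rational rank} Peking Math. J. 1 (2018)
\bibitem{kn:Liu} Y. Liu, {\em The volume of singular K\"ahler-Einstein Fano varieties} Compos. Math. 154 (2018)
\bibitem{kn:Ng} T.-T. Nghiem, {\em On the regularity of conical Calabi-Yau potentials} arXiv:2210.09189
\bibitem{kn:Ros} A. Ros, {\em Compact hypersurfaces with constant higher order mean curvatures} Rev. Mat. Iberoamericana 3 (1987)
\bibitem{kn:Wa} Xiaodong Wang, {\em On a remarkable formula of Jerison and Lee in CR geometry} Math. Res. Lett. 22 (2015)
\bibitem{kn:XZ} C. Xu and Z. Zhuang, {\em Stable degenerations of singularities} J. Amer. Math. Soc. 38 (2025)
\end{thebibliography}
\end{document}
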